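\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{homotopy_theorem}{Homotopy Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\SS{\mathcal S}
\def\TT{\mathcal T}
\def\BB{\mathcal B}
\def\GG{\mathcal G}
\def\n{\mathbf n}
\def\one{\mathbf 1}
\def\CAT{\mathrm{CAT}}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Cold Cuts: the homotopy type of the shift locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calegari's Homotopy Theorem says that the shift locus $\SS_d$ has the homotopy
type of a $(d-1)$-complex, that $\SS_3$ and $\SS_4$ are aspherical, and that
$\SS_3$ is homotopy equivalent to a locally $\CAT(0)$ 2-complex. We give a short
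proof.

To prove asphericity we fill a sphere of polynomials with topological branched
covers whose critical points escape, and then straighten them. No decomposition
of $\SS_d$ is needed and the degree plays no role, so $\SS_d$ is a $K(\pi,1)$ for
every $d$. The same argument proves Calegari's Monodromy Conjecture.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $d\ge2$. The polynomials $z^d+a_2z^{d-2}+\cdots+a_d$ all of whose critical
orbits tend to infinity form an open set $\SS_d\subset\C^{d-1}$, the {\em shift
locus}. We prove the following.

\begin{homotopy_theorem}
For every $d\ge 2$ the space $\SS_d$ is a $K(\pi,1)$, and is homotopy equivalent
to a CW complex of dimension at most $d-1$. The space $\SS_3$ is homotopy
equivalent to a locally finite, piecewise Euclidean, locally $\CAT(0)$ 2-complex.
\end{homotopy_theorem}

This combines Proposition~\ref{prop:dimension} with Theorems~\ref{thm:cat0} and
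\ref{thm:aspherical}. It is due to Calegari \cite{Cal}, except for asphericity
when $d\ge5$, which he suggested and for which I know of no earlier proof.

Most of the work in \cite{Cal} is needed for $d=4$. There the shift locus is
modeled by extended laminations and decomposed over a building. The pieces are
identified with iterated bundles of Hurwitz varieties, and the varieties that
occur are shown to be aspherical by constructing $\CAT(0)$ complexes. We neither
use nor reprove this structure theory. In its place we make three observations.
\begin{enumerate}
\item A topological branched cover $F$ that equals $z^d$ near infinity, and whose
critical points escape, determines a point of $\SS_d$ continuously
(\S~\ref{sec:straightening}).
\item Escape can be forced by finitely many constraints $F^{-1}(W)\subset U$,
where $W$ and $U$ are unions of disks. The branched covers in a fixed homotopy
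class that satisfy a nested family of constraints form a contractible space,
provided there is no obstruction in $\pi_1$. For continuous maps this is
elementary, and one passes to branched covers by erasing the closed components in
the preimages of a few arcs (\S~\ref{sec:covers}).
\item Different polynomials satisfy different constraints. But the complements of
the disks can be made convex in a hyperbolic metric, and intersecting them then
interpolates between the constraints (\S~\ref{sec:general}).
\end{enumerate}
The dimension bound takes a few lines. The $\CAT(0)$ complex is built in
\S~\ref{sec:three}, which is not used elsewhere.

\subsection{Other Work}

The dimension bound comes from DeMarco's theorem \cite{DeM} that $\SS_d$ is Stein,
as Calegari points out; we repeat the short proof. For connectedness, and for the
use of critical heights, see DeMarco--Pilgrim \cite{DP,DP2}. Straightening is
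known in substance \cite{BDK,DM,DP,Cal}; we derive the version we need from
Thurston's pullback iteration. In degree 3 the picture of parameter space goes
back to Branner--Hubbard \cite{BH1,BH2}, and the idea of attaching flat annuli to
flat tori is Calegari's. Our changes there are to read the attachments from a local
normal form, and to choose widths that keep the complex locally finite.

Theorem~\ref{thm:filling} is a parameterized relative of the theorems of Edmonds
\cite{Edm} and Gabai--Kazez \cite{GK} on the existence and uniqueness of branched
covers in a homotopy class. Cutting a family of maps along several parallel
transversals is a device of Hatcher \cite{Hat}. Polynomials with restricted
critical values are studied through noncrossing partitions by Dougherty--McCammond
\cite{DMc}; see also Postel-Vinay \cite{PV1,PV2}. The case of
Theorem~\ref{thm:filling} with no constraints may overlap with that line of work.
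The interpolation in \S~\ref{sec:general} is analogous to Wagoner's use of common
refinements of Markov partitions \cite{Wag}.

\section{The shift locus}\label{sec:shift}

We recall some standard facts; see \cite[Ch.~I]{BH1} and \cite[\S~2]{DP}. For $f$
monic and centered of degree $d$, the {\em height} of $z$ is
$G_f(z):=\lim d^{-n}\log^+|f^n(z)|$. It is continuous in $(f,z)$ and pluriharmonic
where positive, and $G_f\circ f=d\cdot G_f$. The greatest critical height
$h_{\max}$ is a proper function on $\C^{d-1}$. The B\"ottcher coordinate
$\phi_f(z)=z+O(1/z)$ maps $\{G_f>h_{\max}\}$ conformally onto
$\{\log|z|>h_{\max}\}$, conjugates $f$ to $z^d$, and is holomorphic in $f$.

A {\em disk system} is a finite union of disjoint closed Jordan disks. For
$f\in\SS_d$ the Julia set $J_f=\{G_f=0\}$ is a Cantor set, and it moves
holomorphically with $f$, compatibly with the dynamics. If $t>0$ and no $d^nt$ is
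a critical height, then $\{G_f\le t\}$ is a smooth disk system, each of whose disks
meets $J_f$. If moreover $t$ is below all critical heights, $f$ is injective on
each disk.

Polynomials with labeled critical points $c_1,\dots,c_{d-1}$ form another copy of
$\C^{d-1}$. Over $\SS_d$ define, locally and for large $n$,
$$w_j=h_j+i\theta_j:=d^{-n}\log\phi_f(f^n(c_j)).$$
These functions are holomorphic, $h_j$ is the height of $c_j$, and $\theta_j$ is
well defined up to an additive constant.

\begin{lemma}[Discrete fibers]\label{lem:discrete}
The map $(w_1,\dots,w_{d-1})$ has discrete fibers, and is therefore open.
\end{lemma}
\begin{proof}
Work in the open set where $d^n\min h_j>\max h_j$. Fixing all the numbers
$\phi_f(f^n(c_j))$ defines an analytic subset. It fixes the heights, so this subset
is compact, and hence finite.
\end{proof}

\begin{proposition}[Homotopy dimension]\label{prop:dimension}
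$\SS_d$ is connected, and is homotopy equivalent to a CW complex of dimension at
most $d-1$.
\end{proposition}
\begin{proof}
The function $\sum|a_j|^2+\sum1/h_j$ is a continuous exhaustion of $\SS_d$. It is
plurisubharmonic off the hypersurface where critical points collide, and so
everywhere. Thus $\SS_d$ is Stein \cite{Hor}. A Stein manifold of complex dimension
$n$ has the homotopy type of a CW complex of dimension at most $n$ \cite{AF}.

On each component of the labeled shift locus the heights define an open and
proper map to $(0,\infty)^{d-1}$, which is therefore onto. So for every $\rho>1$
each component of $\SS_d$ contains an $f$ with all critical heights equal to
$\log\rho$. Write $f(z)=p_\rho(z):=\rho^dp(z/\rho)$. For large $\rho$, Koebe
distortion applied to $\phi_f^{-1}$ puts $p$ in the set $C$ of monic centered
polynomials with all critical values in $\{1/2\le|z|\le2\}$. This set is compact
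and connected \cite[Lem.~2.2]{DP}. By compactness, $C_\rho:=\{p_\rho:p\in C\}$ lies
in $\SS_d$ for large $\rho$. So each component contains $C_\rho$ for all large
$\rho$, and there is only one component.
\end{proof}

\section{Straightening}\label{sec:straightening}

A {\em branched cover} is a proper map locally modeled, preserving orientation, on
the maps $z^m$. By uniformization, a branched cover of $\C$ is a homeomorphism
followed by a polynomial. Fix $R>1$ and put $D:=\{|z|\le R\}$. Let $\TT$ be the
space of branched covers $F:\C\to\C$ that equal $z^d$ outside $D$ and whose critical
orbits all tend to infinity, with the uniform topology.

\begin{proposition}[Straightening]\label{prop:straighten}
There is a continuous map $\Psi:\TT\to\SS_d$ such that $F$ and $f=\Psi(F)$ are
conjugate on their basins of infinity, by a map equal to $\phi_f^{-1}$ near infinity.
If $F=\psi^{-1}f\psi$, where $f\in\SS_d$ and $\psi$ is a homeomorphism equal to
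$\phi_f^{-1}$ outside $D$, then $\Psi(F)=f$.
\end{proposition}

We use a classical criterion; see \cite[\S~2.8]{McM} and \cite[\S~IV.4]{AS}. Let
$E_0,E_1,\dots$ be finite unions of disjoint unnested annuli in a plane domain
$\Omega$. Suppose that $E_n$ encloses $E_{n+1}$, that $\C-\Omega$ is the set of
points enclosed by every $E_n$, and that the moduli of the annuli are bounded below.
Then every conformal embedding of $\Omega$ in $\C$ is a M\"obius transformation.

\begin{proof}
The basin $\Omega:=\bigcup F^{-n}(\C-D)$ is connected. Pull back the complex
structure of $\C-D$ to make $F$ holomorphic on it. Call a conformal embedding
$\eta:\Omega\to\C$ {\em normalized} if $\eta(z)=z+O(1/z)$.

There is at most one normalized embedding. Indeed, define heights $G$ for $F$ as
for a polynomial. Choose $0<a<b<da$, with $b$ below all critical heights, so that no
interval $d^n[a,b]$ contains a critical height. Let $E_n:=\{a<d^nG<b\}$. The
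components of $\{G<b\}$ are disks without critical points, so $F^n$ maps each
annulus of $E_n$ isomorphically to one of $E_0$. Thus the criterion applies to
$\eta(\Omega)$.

For existence, choose homeomorphisms $\eta_n(z)=z+O(1/z)$ for which $F^n\eta_n^{-1}$
is a polynomial. Then $p_n:=\eta_nF\eta_{n+1}^{-1}$ is a monic centered polynomial.
The map $\eta_n$ is conformal on $F^{-n}(\C-D)$, and $|\eta_n|\le2R$ on $D$ by
Koebe's theorem. So the $\eta_n$ form a normal family on $\Omega$. Every limit is a
normalized embedding, so the whole sequence converges to one, $\eta$. Hence the
$p_n$ converge to a polynomial $f$ with $f\eta=\eta F$. All $d-1$ critical points of
$f$ come from those of $F$, so they escape. Set $\Psi(F):=f$. The last assertion
holds because $\psi|\Omega$ is a normalized embedding.

For continuity, let $F_j\to F$, with embeddings $\xi_j$ and polynomials $f_j$. Pass
to a subsequence so that the $\xi_j$ converge outside $D$; then $f_j$ tends to some
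$f_\infty$. On a compact subset of $\Omega$, and for a fixed large $n$, the maps
$f_j^n\xi_j=\xi_jF_j^n$ converge uniformly. A connected set with small image under
a monic polynomial of degree $d^n$ is uniformly small, so the $\xi_j$ are locally
equicontinuous. Any limit $\xi$ satisfies $f_\infty^n\xi=\xi F^n$, so it is
holomorphic and nonconstant. It is injective by the winding number proof of
Hurwitz's theorem. Thus $\xi=\eta$ and $f_\infty=f$.
\end{proof}

\section{Cuts}\label{sec:covers}

There is no dynamics in this section. Let $\Phi$ be smoothly conjugate to a
polynomial and equal to $z^d$ outside $D$, and put $D^+:=\Phi(D)$. Let
$H\subset\inte D^+$ be a nonempty smooth disk system containing no critical value,
and let $H':=\Phi^{-1}(H)$. We call the disks of $H$ and $H'$ {\em holes}. Put
$$\Sigma:=D^+-\inte H,\qquad \Sigma':=D-\inte H',$$
with basepoints $R^d$ and $R$. Let $\BB$ be the space of branched covers of $\C$ that
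agree with $\Phi$ outside $\Sigma'$, and whose restriction $\Sigma'\to\Sigma$ is
homotopic to that of $\Phi$ rel boundary.

\begin{definition}[Constraint]
A {\em constraint} is a pair of disk systems $W\subset\inte D^+$ and
$U\subset\inte D$ such that
\begin{enumerate}
\item $H\subset\inte W$, $H'\subset\inte U$, and each disk of $W$ contains a disk of
$H$; and
\item $\Phi_*$ takes the image of $\pi_1(\Sigma'-U)$ in $\pi_1(\Sigma')$ into the
subgroup $\pi_1(\Sigma-W)$ of $\pi_1(\Sigma)$.
\end{enumerate}
A map $F$ {\em satisfies} $(W,U)$ if $F^{-1}(W)\subset\inte U$. Constraints
$(W_i,U_i)$ are {\em nested} if $W_1\subset\cdots\subset W_r$ and
$U_1\subset\cdots\subset U_r$.
\end{definition}

\begin{theorem}[Filling]\label{thm:filling}
The maps in $\BB$ that satisfy a finite nested family of constraints form a
nonempty, weakly contractible space.
\end{theorem}
\begin{proof}
Let $B$ be a ball of dimension $k\ge0$, and let $F_s$, $s\in\partial B$, be a family
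of such maps. We must extend it over $B$. By compactness we may enlarge the $W_i$
and shrink the $U_i$ slightly, so that they are smooth and each lies in the interior
of the next.

\medskip\noindent{\em Step 1: fill with continuous maps.}
Triangulate $\Sigma'$ so that each $A_i':=\Sigma'-\inte U_i$ is a subcomplex, and put
$A_i:=\Sigma-W_i$. The constraints say that $F(A_i')\subset A_i$. In the universal
covers, let $\tilde A_i'$ and $\tilde A_i$ be the components over these sets that
contain the basepoints. By (1), $A_i$ is $\pi_1$-injective, so $\tilde A_i$ is
contractible.

For a cell $\sigma$ of $\tilde\Sigma'$ take the largest $i$ for which $\sigma$ lies
in a translate $g\tilde A_i'$, and assign to $\sigma$ the set $\Phi_*(g)\tilde A_i$.
If there is no such $i$, assign $\tilde\Sigma$. By (2) this is well defined. The
assigned sets are contractible, get smaller on passing to faces, and contain the
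values already prescribed. So we can extend equivariantly over the cells
$\sigma\times B$ in turn. We obtain continuous maps $F_s:\Sigma'\to\Sigma$,
$s\in B$, which satisfy the constraints and are homotopic to $\Phi$ rel boundary.
Reparameterize so that they are branched covers for $s$ near $\partial B$.

\medskip\noindent{\em Step 2: choose cuts.}
In each disk of $W_1$ join the holes into a tree by disjoint arcs. In each disk of
$W_2$ join these trees into one by further disjoint arcs between holes, and so on.
Let $Y_i\subset\inte W_i$ be the union of $H$ and the arcs chosen up to stage $i$.
Finally join all the trees, and add one arc to $\partial D^+$. The arcs cut $\Sigma$
into a disk. Thicken them to disjoint strips $e\times[-1,1]$, with the strip inside
$W_i$ when $e\subset Y_i$.

A {\em cut} is the union of the arcs $e\times\{\pm t\}$ over all $e$, for one value
$t\in(0,1)$. Fix $(k+1)d$ different cuts, and color them with $k+1$ colors, $d$ cuts
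to a color. Surround their arcs by disjoint open substrips, called {\em lanes}.

A {\em lift} of a cut $E$ along $F_s$ is a system $E'$ of disjoint proper arcs in
$\Sigma'$, with a $d$-fold covering $E'\to E$ that agrees with $\Phi$ at the
endpoints, such that $F_s$ maps each arc into the lane of the arc it covers. Lifts of
different cuts are disjoint. Arcs lifted from the strips of $Y_i$ lie in
$\inte U_i$.

Lifts always exist. Approximate $F_s$ by a smooth map that equals $\Phi$ near the
boundary, takes interior to interior, and is transverse to $E$. The preimage of an
oriented arc of $E$ is an oriented 1-manifold, with $d$ initial points over one end
and $d$ terminal points over the other. Erase its closed components. The result is
a lift along $F_s$, and also along every nearby map.

For $s\in\partial B$ we make a better choice. There are at most $d-1$ critical
values, so some cut $E$ of each color avoids them. Its true preimage, mapped to $E$
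by $F_s$, is a lift, and varies continuously near $s$.

Now cover $B$ by small closed subpolyhedra $O$, in $k+1$ colors, so that two of the
same color are disjoint. (Take the stars, in the second barycentric subdivision of
a fine triangulation, of the barycenters of the simplices, colored by dimension.)
Over each $O$ choose one cut of its color and a continuous family of lifts, using
true preimages if $O$ meets $\partial B$. Overlapping sets use different cuts.

\medskip\noindent{\em Step 3: rebuild branched covers.}
Triangulate $B$ so that each $O$ is a subcomplex. For a simplex $\sigma$, let $E$ be
the union of the cuts of the sets $O\supset\sigma$, and let $E'_s$ be the union of
their lifts. For $s\in\sigma$ we have a covering of graphs
\begin{equation}\label{eq:graphs}
\partial\Sigma'\cup E'_s\longrightarrow\partial\Sigma\cup E
\end{equation}
that preserves the cyclic order at each vertex. The target is connected and
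$\partial D^+$ has connected preimage, so the source is connected. The target divides
$\Sigma$ into Jordan disks. Hence the source divides $\Sigma'$ into Jordan disks, and
the boundary of each covers the boundary of a target disk, preserving orientation.

A covering $\beta$ of the unit circle extends to a branched cover of the disk by
coning. Any other branched extension $F$ deforms canonically to the cone by the
Alexander trick: use $tF(z/t)$ on $|z|\le t$, and the cone on $|z|\ge t$. Our disks
can be identified with the unit disk continuously in $s\in\sigma$, since the Riemann
map of a Jordan domain depends continuously, up to the boundary, on the boundary
curve \cite[Thm.~2.11]{Pom}. So a family of branched covers extending
\eqref{eq:graphs} over $\partial\sigma$ continues over $\sigma$.

The faces of $\sigma$ use all the cuts that $\sigma$ does. By induction on skeleta we
therefore get branched covers $\hat F_s$, $s\in B$, equal to $F_s$ on $\partial B$.
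They lie in $\BB$. Indeed, $\hat F_s$ and $F_s$ are homotopic on $E'_s$ within the
lanes, the complementary regions are disks, and $\Sigma$ is aspherical.

\medskip\noindent{\em Step 4: restore the constraints.}
Each arc of $Y_i$ lies in a rectangle between two arcs of a cut in use at $s$. The
preimage under $\hat F_s$ of the boundary of this rectangle lies in $\inte U_i$.
Since $\C-\inte U_i$ is connected and unbounded, so does the preimage of the whole
rectangle. By compactness $Y_i$ has a neighborhood $N_i$ with
$\hat F_s^{-1}(N_i)\subset\inte U_i$ for all $s$.

There is an isotopy $\kappa_t$ from the identity, supported in $\inte\Sigma$, with
$\kappa_t(W_i)\subset W_i$ and $\kappa_1(W_i)\subset N_i$ for all $i$. To get it,
choose for $i=r,\dots,1$ an isotopy supported near $W_i$ and fixed near $Y_i$, which
shrinks $W_i$ within itself into the part of $N_i$ fixed by the earlier choices.
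Then perform these isotopies in the opposite order.

The maps $\kappa_1^{-1}\hat F_s$ satisfy the constraints for all $s\in B$. On
$\partial B$ the maps $\kappa_t^{-1}F_s$ satisfy them too, and join this family to
the given one.
\end{proof}

\section{Degree 3}\label{sec:three}

\subsection{Level sets}

Write $f=z^3-3a^2z+b$, with $c_1=a$ and $c_2=-a$. We use the {\em wringing} of
Branner--Hubbard \cite[Ch.~II]{BH1}. This is a continuous action $f\mapsto u\cdot f$,
by quasiconformal conjugacies depending holomorphically on $u$, of the group of maps
$h+i\theta\mapsto uh+i\theta$ with $\operatorname{Re}u>0$. It replaces $w_j$ by
$uh_j+i\theta_j$. Taking $u$ real shows that $\SS_3\cong X\times(0,\infty)$, where
$X:=\SS_3\cap\{h_{\max}=1\}$. Let $h:X\to(0,1]$ be the smaller critical height; it is
a proper function.

Label the critical points so that $h_1=1$. Varying $u$ shows that $w_1$ is a
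submersion. On the curve where $w_1$ is constant, Lemma~\ref{lem:discrete} gives a
local coordinate $\zeta$ with $w_2=\text{const}+\zeta^m$ for some $m\ge1$. Wringing
this curve by $u=1+it$ gives local coordinates $(t,\zeta)$ on $\{h_1=1\}$ in which
\begin{equation}\label{eq:normal}
\theta_1=t,\qquad h_2=\text{const}+\operatorname{Re}\zeta^m,\qquad
\theta_2=\operatorname{Im}\zeta^m+th_2 .
\end{equation}
By properness, the points with $m\ge2$ form {\em singular circles}, finitely many in
each set $\{h\ge\epsilon\}$.

Give the level sets the metric $d\theta_1^2+d\theta_2^2$. By \eqref{eq:normal}, a
level is locally a union of $2m$ flat half-planes along a line of slope
$d\theta_2/d\theta_1=h$. Nonsingular levels are therefore unions of flat tori.
Varying $h$ with $\theta_1,\theta_2$ fixed makes the region between consecutive
singular levels a product. It also maps each torus to the levels at the two ends,
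locally onto two adjacent half-planes, and so by a local isometry.

On the top level we must forget the labels; that is, we divide by the isometric
involution $a\mapsto-a$. Along $a=0$ we have $m=3$, since the critical values differ
by $4a^3$ and their forward orbits contain no critical point. There the involution
identifies opposite half-planes, leaving three. So $K_0:=\{h=1\}$ is a compact
locally $\CAT(0)$ 2-complex, and the tori just below map to it by local isometries.

\begin{lemma}[Saddles]\label{lem:saddle}
On a singular circle with $h<1$ we have $m=2$, and the two sectors in which $h$
increases meet the same torus just above.
\end{lemma}
\begin{proof}
Let $f$ lie on the circle, and put $v:=f(c_2)$. For small $\epsilon$, let $\Delta$ be
the disk of $\{G_f\le3h+\epsilon\}$ containing $v$. Choose homeomorphisms $g_x$
supported in $\Delta$, continuous in $x\in\inte\Delta$, with $g_x(v)=x$ and
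$g_v=\mathrm{id}$. If $G_f(x)>3h-\epsilon$, the critical values $f(c_1)$ and $x$ of
$g_xf$ have the same orbits under $g_xf$ as under $f$, since these orbits do not
return to $\Delta$. Conjugate $g_xf$ into $\TT$ by a fixed homeomorphism equal to
$\phi_f^{-1}$ near infinity, and straighten.

We get a continuous family $f_x\in X$ with $f_v=f$, on which $w_1$ is constant and
$w_2=3^{-n-1}\log\phi_f(f^n(x))$. As a function of $x$ this has local degree at most
$2$ at $v$, because the orbit of $v$ meets $c_1$ at most once and never meets $c_2$.
So $m=2$, and $x\mapsto\zeta$ is a local homeomorphism. For small $\delta>0$ the set
$\Delta\cap\{G_f=3h+\delta\}$ is a single circle. Its image is a connected subset of
one level of $h$ that meets both sectors.
\end{proof}

Thus, up to homotopy, descending past a singular circle attaches a {\em band} (an
annulus or a M\"obius band) to a single torus $T$, along closed geodesics. All the
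bands on $T$ are attached along disjoint curves of one slope $\beta_T$. Call the
tori immediately below them the {\em children} of $T$. Each child $T'$ is made
alternately of annuli of $T$ and of bands, a M\"obius band being replaced by its
annular double cover. Let $\alpha_{T'}$ be the slope of the cores of these annuli.
Singular circles on different levels have different slopes, so $\alpha_{T'}$ and
$\beta_{T'}$ have intersection number $i_{T'}\ge1$. We count generations starting
from $0$ at the tori just below $K_0$; each generation is finite.

\subsection{The complex}

\begin{theorem}[$\CAT(0)$ 2-complex]\label{thm:cat0}
$\SS_3$ is homotopy equivalent to a locally finite, piecewise Euclidean, locally
$\CAT(0)$ 2-complex.
\end{theorem}
\begin{proof}
Suppose the part of $X$ above generation $n$ is modeled by a compact locally
$\CAT(0)$ complex $K_n$, and that each torus $T$ of generation $n$ has a flat metric
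for which its map to $K_n$ is a local isometry. Realize the attaching curves on $T$
by disjoint closed geodesics, in the right cyclic order. They have equal lengths, so
we can attach flat bands of any width $\omega_T$ along their images in $K_n$. Gluing
along closed local geodesics preserves nonpositive curvature \cite[Ch.~II.11]{BrH},
so the result $K_{n+1}$ is locally $\CAT(0)$. The children inherit flat metrics. They
map to $K_{n+1}$ by local isometries, because near a seam any path from the band to
$K_n$ crosses the seam. By induction we get $K:=\bigcup K_n\simeq X$.

It remains to make $K$ locally finite. It is enough that the attaching curves on tori
of generation $n+2$ miss $K_n$, for then each $K_n$ meets only finitely many bands.

Let $T$ have generation $n$, with a child $T'$ and a grandchild $T''$ below $T'$.
As $\omega_T\to\infty$, the length $|\beta_{T'}|$ tends to infinity, and the angle
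between $\alpha_{T'}$ and $\beta_{T'}$ tends to $\pi/2$. We always take widths large
enough that these angles exceed $\pi/6$.

The preimage of $K_n$ in $T'$ consists of annuli that do not depend on $\omega_T$.
The attaching curves on $T'$ divide them into a fixed number of parallelograms. The
sum of their diameters is at most some $C$, independent of $\omega_T$ and of the
positions of these curves. The preimage of $K_n$ in $T''$ consists of some of these
parallelograms. Choose $\omega_T$ so that $|\beta_{T'}|>2Ci_{T''}$ for all such $T'$
and $T''$.

We have $|\alpha_{T''}|=|\beta_{T'}|$. So the closed geodesics of slope $\beta_{T''}$
are parameterized by a circle of transverse length
$$|\alpha_{T''}|\,\sin\angle(\alpha_{T''},\beta_{T''})\,/\,i_{T''}>C .$$
An open interval of them therefore misses the parallelograms, and we choose all the
attaching curves on $T''$ from this interval.
\end{proof}

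\section{Degree 4 and above}\label{sec:general}

The argument in this section applies equally in degrees $2$ and $3$.

\begin{theorem}[$K(\pi,1)$]\label{thm:aspherical}
$\pi_k(\SS_d)=0$ for all $k\ge2$ and $d\ge2$.
\end{theorem}

Fix a continuous family $f_s\in\SS_d$, $s\in S^k$, and write $G_s$, $J_s$, $\phi_s$
for the associated objects. Choose $R$ so that $r:=\log R$ exceeds all the critical
heights. We shall conjugate the family into $\TT$ and contract it there.

\subsection{Markings}

Fix a basepoint $o\in S^k$ and a diffeomorphism $\psi$ of $\C$ equal to $\phi_o^{-1}$
outside $D$. Put $\Phi:=\psi^{-1}f_o\psi$, $J:=\psi^{-1}(J_o)$ and
$\Gamma:=\pi_1(\C-J)$, using the invariant ray $[R,\infty)$ as basepoint.

Holomorphic motions extend locally to the whole plane \cite{BR}. So along any path
from $o$ to $s$ we can continue $\psi$ to a homeomorphism that equals $\phi_s^{-1}$
outside $D$ and takes $J$ to $J_s$. Call this a {\em marking} of $f_s$. Since $S^k$
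is simply connected, it is unique up to isotopy rel $J\cup(\C-D)$. We write $x(s)$ for
the image of $x\in J$. A marking identifies $f_s$ with $\Phi$ both on $J$ and on
$\Gamma$.

Let $O_\lambda$, $\lambda\in\Lambda$, be the closed vertex stars of a fine
triangulation of $S^k$. Choose distinct $t_\lambda\in(r,r\sqrt d)$ so that no number
$t_{\lambda,n}:=d^{-n/2}t_\lambda$, $n\in\Z$, is a critical height of $f_s$ for
$s\in O_\lambda$. For such $s$ define disk systems
$$L_{\lambda,0}(s):=\{G_s\le r\},\qquad
L_{\lambda,n}(s):=\{G_s\le t_{\lambda,n}\}\quad(n\ge1).$$
They move by isotopy with $s$, and
\begin{equation}\label{eq:levels}
f_s^{-1}(L_{\lambda,n}(s))\subset\inte L_{\lambda,n+1}(s).
\end{equation}
Under the marking, $\pi_1(\C-L_{\lambda,n}(s))$ becomes a finitely generated subgroup
$\Gamma_{\lambda,n}\subset\Gamma$, independent of $s\in O_\lambda$. For each $\lambda$
these subgroups increase and exhaust $\Gamma$, and
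\begin{equation}\label{eq:groups}
\Phi_*(\Gamma_{\lambda,n+1})\subset\Gamma_{\lambda,n}.
\end{equation}

Fix $\nu\in\Lambda$ and $m\ge1$ with $t_{\nu,m}$ below all critical heights. Then
choose $M>N>m$ so that
\begin{equation}\label{eq:MN}
\Gamma_{\nu,m}\subset\Gamma_{\mu,N}\subset\Gamma_{\lambda,M}
\quad\text{for all }\lambda,\mu.
\end{equation}
From now on all indices $n$ are at most $M+N$.

\subsection{Convex representatives}

Give $D-J$ the hyperbolic metric of its double, so that $\partial D$ is a geodesic.
There are no cusps, since $J$ is perfect. For $n\ge1$, the group
$\Gamma_{\lambda,n}$ is carried by a compact {\em core} with geodesic boundary that
contains $\partial D$; if the group is cyclic, the core is just $\partial D$. Let
$V_{\lambda,n}$ be the closed neighborhood of the core of radius
$\epsilon/t_{\lambda,n}$, with $\epsilon$ so small that this only adds collars. The
closure of $D-V_{\lambda,n}$ is a disk system $U_{\lambda,n}$. Larger groups have
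larger cores, and the radius grows with $n$, so \eqref{eq:MN} gives
\begin{equation}\label{eq:nest}
U_{\lambda,M}\subset U_{\mu,N}\subset U_{\nu,m}.
\end{equation}

For a multi-index $\n=(n_\lambda)$ with positive entries, let $V_\n$ be the component
of $\bigcap_\lambda V_{\lambda,n_\lambda}$ that contains $\partial D$. It is compact,
connected and locally convex, and has interior, so it is a subsurface. The closure of
$D-V_\n$ is a disk system $U_\n$, each of whose disks contains a disk of some
$U_{\lambda,n_\lambda}$. If some entry of $\n$ is $0$, put $U_\n:=D$. In either case
\begin{equation}\label{eq:meet}
\pi_1(\C-U_\n)=\bigcap_\lambda\Gamma_{\lambda,n_\lambda},
\end{equation}
because a geodesic loop based at $R$ lies in every core whose group contains it.

Choose a finite set $Q\subset J$ that meets every disk of every $U_{\lambda,n}$ and
is disjoint from $Q':=\Phi^{-1}(Q)$. Let $H$ consist of tiny round disks about the
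points of $Q$, and define $H'$ and $\BB$ as in \S~\ref{sec:covers}. Write
$\one:=(1,\dots,1)$. By \eqref{eq:groups} and \eqref{eq:meet}, each pair
$(U_\n,U_{\n+\one})$ is a constraint.

Let $Z$ be the set of points of $[0,M]^\Lambda$ with some coordinate equal to $0$. It
is star-shaped, and so contractible. Give it the standard triangulation, whose
simplices are the chains of integer points $\n_0\le\cdots\le\n_p\le\n_0+\one$. For a
vertex $\n$ put
$$\BB_\n:=\{F\in\BB:\ F^{-1}(U_{\n+j\one})\subset\inte U_{\n+(j+1)\one}
\text{ for }0\le j<N\}.$$

\begin{lemma}[Escape]\label{lem:escape}
Each $\BB_\n$ is contained in $\TT$. If $\n_0,\dots,\n_p$ span a simplex of $Z$, then
$\bigcap_i\BB_{\n_i}$ is nonempty and weakly contractible.
\end{lemma}
\begin{proof}
Suppose that a critical point $c$ of $F\in\BB_\n$ does not escape. Then
$F^N(c)\in D=U_\n$, so $F(c)$ lies in a disk $W$ of $U_{\n+(N-1)\one}$. The component
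of $F^{-1}(W)$ containing $c$ has degree at least $2$, so it contains two points of
$Q'$ over one point of $Q\cap W$. By \eqref{eq:nest} it lies in
$U_{\n+N\one}\subset U_{\nu,m}$. But $F=\Phi$ on $Q'$, and by the choice of $m$ the
map $\Phi$ is injective on the part of $J$ in any disk of $U_{\nu,m}$. This is a
contradiction.

For a simplex, the multi-indices $\n_i+j\one$ are totally ordered. So the constraints
are nested, and Theorem~\ref{thm:filling} applies.
\end{proof}

\subsection{Conjugation}

We need a classical fact about a compact planar surface. The identity component of
its diffeomorphism group rel boundary is contractible. So is each component of the
space of systems of disjoint, unparameterized, homotopically nontrivial simple closed
curves in its interior. (See \cite{ES,Gra}; for several curves, cut along one at a
time.) Hence the diffeomorphisms in a given isotopy class that carry one such system
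to another form a weakly contractible space, if there are any.

\begin{lemma}[Conjugation]\label{lem:conjugate}
There is a continuous family of diffeomorphisms $\psi_s$, equal to $\phi_s^{-1}$
outside $D$, such that $F_s:=\psi_s^{-1}f_s\psi_s$ lies in $\BB$, and
$\psi_s(U_{\lambda,n})=L_{\lambda,n}(s)$ for $s\in O_\lambda$ and $1\le n\le M+N$.
\end{lemma}
\begin{proof}
Define $\iota_s$ to be $\phi_s^{-1}$ outside $D$, and $\psi+q(s)-q(o)$ on the hole
about $q\in Q$. On the hole about $q'\in Q'$ let it be $f_s^{-1}\iota_s\Phi$, using
the branch that takes $q'$ to $q'(s)$. For small enough holes $\iota_s$ is an
embedding, the holes lie inside every $U_{\lambda,n}$, and their images lie inside
every $L_{\lambda,n}(s)$.

By isotopy extension, the diffeomorphisms of $\C$ extending $\iota_s$ form a bundle
over $S^k$. Since $S^k$ is simply connected, continuation of $\psi$ selects a
component $\GG_s$ of each fiber. Every element of $\GG_s$ conjugates $f_s$ into $\BB$,
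and is isotopic to a marking rel $Q\cup Q'\cup(\C-D)$.

Fix $s$. The curves $\partial L_{\lambda,n}(s)$ with $O_\lambda\ni s$ are pairwise
disjoint, being level curves of $G_s$. Pulled back by a marking, they are therefore
simultaneously isotopic in $D-J$ to the curves $\partial U_{\lambda,n}$. Here parallel
curves come in the correct order, because the collar width decreases with height. So
some element of $\GG_s$ has all the required properties at $s$.

Each of the curves encloses a hole. Thus, for any set of indices $\lambda$, the
elements of $\GG_s$ that are correct for these indices form a bundle over
$\bigcap O_\lambda$ with weakly contractible fibers. Now choose $\psi_s$ by induction
over the skeleta of $S^k$.
\end{proof}

\subsection{$K(\pi,1)$}

\begin{proof}[Proof of Theorem~\ref{thm:aspherical}]
The interiors of the $O_\lambda$ cover $S^k$, so there is a map $\tau:S^k\to Z$ with
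$\tau_\lambda=M$ outside $O_\lambda$. Extend it to a map $\tau:B^{k+1}\to Z$.

We claim that $F_s\in\BB_\n$ whenever $s\in S^k$ and $\tau(s)$ lies in the open star
of $\n$. If $s\notin O_\lambda$ then $n_\lambda=M$. Among the indices $\mu$ with
$n_\mu=0$ take the one with the largest $t_\mu$; then $s\in O_\mu$. For
$1\le j\le N$ and every $\lambda$ we have $U_{\lambda,n_\lambda+j}\subset U_{\mu,j}$.
This follows from \eqref{eq:nest} if $s\notin O_\lambda$, and from
Lemma~\ref{lem:conjugate}, by comparing heights, if $s\in O_\lambda$. Hence
$\psi_s(U_{\n+j\one})=L_{\mu,j}(s)$ for $0\le j\le N$, and \eqref{eq:levels} proves
the claim.

Triangulate $B^{k+1}$ so finely that $\tau$ maps each closed simplex $\sigma$ into the
open star of some vertex. Let $\BB(\sigma)$ be the intersection of the $\BB_\n$ over
all such vertices $\n$. These vertices span a simplex, so by Lemma~\ref{lem:escape}
$\BB(\sigma)$ is a nonempty, weakly contractible subset of $\TT$. It gets smaller on
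passing to faces, and by the claim it contains $F_s$ for $s\in\sigma\cap S^k$. So
$s\mapsto F_s$ extends, simplex by simplex, to a map $B^{k+1}\to\TT$. By
Proposition~\ref{prop:straighten}, its composition with $\Psi$ extends $s\mapsto f_s$.
\end{proof}

This completes the proof of the Homotopy Theorem.

\section{Fundamental Groups}

Continuing a marking around a loop gives the {\em monodromy} of $\pi_1(\SS_d)$, with
values in the mapping class group of $(D,J)$ rel $\partial D$. Calegari
\cite[\S~10]{Cal} conjectures that it is injective, and announces the case $d=3$ as
joint work with Bavard and He. The case $k=1$ of our argument proves this.

\begin{theorem}[Monodromy]
The monodromy is injective for every $d\ge2$.
\end{theorem}
\begin{proof}
Let $f_s$, $s\in S^1$, have trivial monodromy. Simple connectivity was used twice in
\S~\ref{sec:general}. The first use was to make markings single-valued, which now
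holds by hypothesis. So the markings can be chosen to form a loop of homeomorphisms
$\chi_s$. The winding number of $\chi_s(x)-\chi_s(y)$ is the same for all $x\ne y$ in
$\C$, and it is zero, as one sees near infinity.

The second use was to make $\GG_s$ single-valued. Around the loop this component can
change only by twists about the holes. The number of twists at $x\in Q\cup Q'$ is, up
to sign, the winding number of the derivative of $\iota_s$ at $x$, less the winding
number just computed. For $x\in Q$ the derivative is constant. For $x\in Q'$ it winds
like $1/f_s'(x(s))$. As $y\to x$ in $J$, the quotient
$$\frac{f_s(y(s))-f_s(x(s))}{y(s)-x(s)}$$
converges uniformly to $f_s'(x(s))\ne0$, and its numerator and denominator both have
winding number zero. So there are no twists, and the proof of
Theorem~\ref{thm:aspherical} contracts the loop.
\end{proof}

\end{document}
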